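# Finite-dimensional Projections and Near-optimal Price Discrimination for Log-concave Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multi-dimensional screening with any number of outcomes and an agent whose type is drawn from a log-concave distribution with arbitrary correlations. For non-negative values, we show that a $1-\epsilon$ fraction of the optimal revenue is earned by a tariff whose number of plans depends only on $\epsilon$. A plan charges a flat fee for any lottery close to a base lottery. Up to a small error, the agent's preferences over plans depend on a bounded number of linear functions of the type. Such a tariff can be computed from samples in polynomial time for each fixed $\epsilon$. This gives a polynomial-time approximation scheme for the optimal randomized mechanism, for unit-demand preferences, additive preferences, and general feasibility constraints over which surplus can be maximized.

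## 1 Introduction

A monopolist with many versions of a product must decide which differences among consumers are worth screening. The exactly optimal mechanism may respond to all of them and may offer infinitely many lotteries. Haghpanah and Hartline (2014) identified correlation conditions under which one number, the consumer's value for her favorite version, is all that matters. This paper asks how many numbers matter when such conditions fail. For log-concave distributions of tastes, and up to an arbitrarily small loss of revenue, the answer is a constant. It does not depend on the number of versions, the feasibility constraints, or the correlations.

The mechanisms that achieve this resemble subscription plans. The seller designs $K$ base lotteries and sets a fee for each. A consumer who pays a fee may replace the base lottery with any nearby lottery at no further charge. Two lotteries are near each other if the difference in their values has small standard deviation in the population. Our first result (Theorem 8) is that $K(\epsilon)$ plans earn a $1-\epsilon$ fraction of the optimal revenue. Our second (Theorem 12) is that such plans can be found in polynomial time from samples. To our knowledge, no approximation scheme was known for general outcome spaces even with Gaussian types.

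Log-concave distributions include Gaussians with any covariance, uniform distributions on convex sets, and the logit model with normal random coefficients. The class is closed under linear maps and under truncation to convex sets. When values can be negative or production is costly, our loss is an $\epsilon$ fraction of the scale of values instead of an $\epsilon$ fraction of revenue.

To see why plans are useful, consider $m$ versions with independent values, uniform on $[0,1]$. The uniform lottery is worth about $1/2$. A lottery over the consumer's best $\sqrt m$ versions is worth about $1$, yet its distance from the uniform lottery is at most $m^{-1/4}$. Thus the right to customize within a small radius can be very valuable. What the small radius ensures is that this right is worth nearly the same amount to almost all consumers. The seller can therefore charge for it without leaving information rent.

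The proof transforms an arbitrary mechanism into such a tariff in two steps. First, we break near-ties in favor of diversified lotteries and show that the resulting allocations fall into a bounded number of clusters. Second, we turn clusters into plans. The difficulty in the second step is that the radius must be small relative to the number of plans, while smaller clusters are more numerous. We resolve it by taking the base lotteries from a coarse clustering and the radius from a much finer one. A telescoping argument shows that, for some pair of consecutive scales, the choices lying between them can be averaged out at little cost.

The constant $K(\epsilon)$ given by the proof is extremely large, so the results are qualitative. They use the recently proved Kannan–Lovász–Simonovits (KLS) inequality, stated in Section 2.

### 1.1 Related Work

Exact solutions of multi-dimensional screening problems rest on integration by parts and duality (Armstrong, 1996; Rochet and Choné, 1998; Haghpanah and Hartline, 2014; Daskalakis et al., 2017). Lotteries can be necessary even for uniform distributions (Thanassoulis, 2004), and exactly optimal menus are generically infinite (Lahr et al., 2026). The economic idea closest to ours is due to Armstrong (1999) and Bakos and Brynjolfsson (1999): with many goods, idiosyncratic tastes average out and can be extracted with fixed fees. Armstrong also uses menus of two-part tariffs to screen a common taste parameter. In those models the division of tastes into common and idiosyncratic parts is assumed. Here it is derived, and it depends on the mechanism.

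Most approximation results assume independent values. Constant factors are known for unit-demand and additive agents (Chawla et al., 2007; Babaioff et al., 2014). Polynomial-time approximation schemes are known under monotone hazard rates (Cai and Daskalakis, 2011; Cai and Huang, 2013), and Kothari et al. (2019) give a quasi-polynomial scheme for a unit-demand agent. Independence and log-concavity are incomparable assumptions. The reduction from revenue to surplus of Cai et al. (2012) allows correlation, but its running time is polynomial in the number of types.

Under unrestricted correlation, bounded menus guarantee no positive fraction of revenue (Briest et al., 2015; Hart and Nisan, 2019), and learning requires exponentially many samples (Dughmi et al., 2014). There are positive results for graphical models (Brustle et al., 2020; Cai and Oikonomou, 2021) and for types assumed to lie near a low-dimensional subspace (Cai and Daskalakis, 2022). Log-concave types need not have either structure.

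Our clustering step is in the spirit of the junta theorems of Friedgut (1998) and Austin (2016). De et al. (2026) and Nadimpalli (2026) approximate a Gaussian supremum by clustering its index set and replacing the choice within each cluster by a constant. The conflict between the size and the number of clusters already appears in their work, where it is resolved with Gaussian tools. Zhang (2026) splits a log-concave supremum into a low-information part and a remainder in order to compare moments. We take the use of rapidly separated scales from the strong regularity lemma (Alon et al., 2000).

## 2 Preliminaries

There is a single agent. The allocation space $X\subset\mathbb R^m$ is compact and convex and contains $0$. An agent of type $t\in\mathbb R^m$ has utility $t\cdot x-p$ for the *option* $(x,p)$ with allocation $x$ and price $p$. The model includes the following settings.

- *Multiple outcomes (unit demand):* $X=\{x\ge0:\sum_i x_i\le1\}$.
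- *Multiple products with additive preferences:* $X=[0,1]^m$, or the convex hull of any family of feasible bundles that includes the empty one.

A mechanism measurably assigns an option to each type, so that every type weakly prefers its option to those of other types and to $(0,0)$. Let $\mathrm{OPT}$ be the supremum of expected revenue over mechanisms.

The type distribution $\mu$ is *log-concave*. That is, for compact sets $S,S'$ and $\gamma\in(0,1)$,
$$\mu\big((1-\gamma)S+\gamma S'\big)\ge\mu(S)^{1-\gamma}\mu(S')^{\gamma}.\tag{1}$$
Equivalently, $\mu$ has a log-concave density on an affine subspace $T$. The scale of values is measured by
$$\|t\|=\max_{x\in X}|t\cdot x|,\qquad W=\big(\mathbf E\|t\|^2\big)^{1/2}.$$
Clearly $\mathrm{OPT}\le W$.

**Lemma 1** (Borell, 1974). *There is a universal constant $C$ such that $\mathbf E\,q(t)^4\le C\,(\mathbf E\,q(t)^2)^2$ for every seminorm $q$ and every log-concave random vector $t$.*

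Say that values are *non-negative* if $t\cdot x\ge0$ for all $x\in X$ and all $t$ in the support. In that case, offer the agent any allocation at price $W/3$. By Lemma 1 and the Paley–Zygmund inequality, $\|t\|\ge W/2$ with probability at least $9/(16C)$. Hence
$$\mathrm{OPT}\ge W/(6C).\tag{2}$$
It therefore suffices to bound revenue losses by $\epsilon W$.

Ignoring the trivial case of a point mass, write $t=\bar t+Lz$. Here $\bar t=\mathbf E\,t$, the matrix $L$ is injective, and $z\in\mathbb R^n$ is log-concave and *isotropic* (mean zero, identity covariance). The *loading* of an allocation $x$ is $\hat x=L^{\top}x$, so that $t\cdot x=\bar t\cdot x+z\cdot\hat x$. The standard deviation of $t\cdot x$ is the Euclidean length $\sigma(x)=|\hat x|$, which is at most $W$ on $X$. Lipschitz constants of functions on $T$ always refer to Euclidean distance in $z$.

**Lemma 2** (KLS inequality; Bizeul, Klartag and Lehec, 2026, Theorem 1.1). *There is a universal constant $\kappa\ge1$ such that, for every isotropic log-concave $z$ and every locally Lipschitz, square-integrable $f$,*
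$$\operatorname{Var}f(z)\le\kappa\,\mathbf E|\nabla f(z)|^2 .$$

See also Song and Zhang (2026) and Balasubramanian and Kasiviswanathan (2026). The inequality is classical for Gaussians and for linear images of independent log-concave variables.

The *regret* of an option is the agent's best available utility minus its utility for that option. The following discounting argument is standard and is usually attributed to Nisan (see Chawla et al., 2007).

**Lemma 3.** *Suppose an option with price $p$ has regret at most $r$. Multiply all prices by $1-\eta$. If an option with original price $p'$ has regret at most $r'$ at the new prices, then $p'\ge p-(r+r')/\eta$.*

*Proof.* Let $v,v'$ be the agent's values for the two options. Add the inequalities $v-p\ge v'-p'-r$ and $v'-(1-\eta)p'\ge v-(1-\eta)p-r'$. ∎

## 3 Smooth Assignments and Clusters

This section replaces a near-optimal mechanism by an assignment of options whose loadings fall into a bounded number of clusters. In the proofs of Sections 3 and 4 we scale values so that $W\le1$, and we fix an accuracy $\alpha=1/J$ for an integer $J\ge2$.

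**Definition 1.** A map $x:T\to X$ is *$\alpha$-smooth* if $\alpha\,|\hat x(t)-\hat x(s)|^2\le2\|t-s\|$ for all $t,s\in T$.

### 3.1 Smoothing a Mechanism

**Lemma 4.** *There is a closed set of options $\mathcal M\subset X\times[0,\infty)$ containing $(0,0)$, with utility function $u(t)=\max_{(x,p)\in\mathcal M}(t\cdot x-p)$, and a measurable assignment $(x(t),p(t))\in\mathcal M$, such that:*

*(a) $t\cdot x(t)-p(t)\ge u(t)-\alpha/2$ and $p(t)\le\|t\|$;*

*(b) $\mathbf E\,p(t)\ge\mathrm{OPT}-3\sqrt\alpha$;*

*(c) the map $x$ is $\alpha$-smooth.*

*Proof.* Take a mechanism $(x^*,p^*)$ with revenue at least $\mathrm{OPT}-\alpha$. Let $\mathcal M_0$ be the closed convex hull of $(0,0)$ and the mechanism's options with non-negative prices. Obtain $\mathcal M$ by multiplying all prices in $\mathcal M_0$ by $1-\sqrt\alpha$. For each $t\in T$, let $(x(t),p(t))$ maximize
$$t\cdot x-p-\tfrac\alpha2|\hat x|^2$$
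over $\mathcal M$. Only options with $p\le\|t\|$ can do as well as $(0,0)$. So the maximum is attained, and a measurable maximizer exists. Since $|\hat x|\le1$, part (a) follows.

If $p^*(t)\ge0$, the original option of $t$ has zero regret in $\mathcal M_0$. Lemma 3 then gives $p(t)\ge(1-\sqrt\alpha)(p^*(t)-\sqrt\alpha/2)$. This inequality is trivial if $p^*(t)<0$. Taking expectations and using $\mathrm{OPT}\le1$ gives (b).

Since $\mathcal M$ is convex, the first-order condition for type $t$ gives
$$t\cdot\big(x(s)-x(t)\big)-\big(p(s)-p(t)\big)-\alpha\,\hat x(t)\cdot\big(\hat x(s)-\hat x(t)\big)\le0.$$
Adding the same inequality with $s$ and $t$ exchanged yields
$$\alpha|\hat x(t)-\hat x(s)|^2\le(t-s)\cdot\big(x(t)-x(s)\big)\le2\|t-s\|.\qquad∎$$

### 3.2 Clustering the Loadings

**Proposition 5.** *For all $\alpha,\delta,\beta\in(0,1)$ there is an integer $N(\alpha,\delta,\beta)$, independent of $m$, $X$ and $\mu$, with the following property. For every $\alpha$-smooth map $x:T\to X$, there are at most $N(\alpha,\delta,\beta)$ disjoint Borel sets of types, of total probability at least $1-\beta$, on each of which the loadings $\hat x(t)$ have diameter at most $\delta$.*

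Smoothness is needed here. With independent uniform values, giving each type its favorite outcome produces $m$ equally likely, well-separated loadings.

The proof uses two lemmas. The first says that a smooth map cannot spread its loadings over many isolated directions, as that example does. The second says that loadings spread out in any other way generate approximately Gaussian values. Such values would too often exceed the agent's value for its best allocation.

Let $R=\sqrt{2/\beta}$ and $T_R=\{t\in T:\|t\|\le R\}$. This set is convex and has probability at least $1-\beta/2\ge1/2$. Define $Y=\hat x(t)\mathbf 1\{t\in T_R\}$ and $\Gamma=\mathbf E\,YY^\top$. Then $|Y|\le1$, and so $\operatorname{tr}\Gamma\le1$.

**Lemma 6.** *Let $a\in(0,1)$, $\gamma=\alpha a^2/(16R)$ and $D=64/a^4$. For every $\theta$ with $|\theta|\le1$,*
$$\Pr[\,|Y\cdot\theta|\ge a\,]\le D\,\big(\mathbf E(Y\cdot\theta)^2\big)^{1+\gamma}.\tag{3}$$

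*Proof.* Let $S\subset T_R$ be the event on the left. Take $t\in S$ and $s\in T_R$, and let $t'=(1-\gamma)t+\gamma s$. Then $t'\in T_R$ and $\|t'-t\|\le2\gamma R$. Smoothness gives $|\hat x(t')-\hat x(t)|\le a/2$, and therefore $|Y(t')\cdot\theta|\ge a/2$. By (1), applied to compact subsets of $S$ and $T_R$, and by Chebyshev's inequality,
$$\tfrac12\mu(S)^{1-\gamma}\le\Pr[\,|Y\cdot\theta|\ge a/2\,]\le4\,\mathbf E(Y\cdot\theta)^2/a^2 .$$
Multiply by $2$, raise to the power $1+\gamma$, and use $\mu(S)\le\mu(S)^{1-\gamma^2}$. ∎

**Lemma 7.** *Let $\xi$ be a random vector independent of $z$, with $|\xi|\le1$ and $\mathbf E\,\xi\xi^\top\preceq\lambda I$. Suppose that (3) holds with $\xi$ in place of $Y$ for all $|\theta|\le1$. Let $g$ be an independent standard normal variable. If $\varphi$ is a bounded smooth function whose first three derivatives are bounded by $1$ in absolute value, then*
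$$\big|\mathbf E\varphi(\xi\cdot z)-\mathbf E\varphi(|\xi|g)\big|\le\kappa\Big(4a+\frac{2D\lambda^\gamma}{1-2^{-\gamma}}\Big)^{1/2}.\tag{4}$$

The proof of Lemma 7 is in Appendix A.

*Proof of Proposition 5.* Let $\tau(k)$ be the sum of all but the $k$ largest eigenvalues of $\Gamma$, and let $v=\beta\delta^2/32$. We show that $\tau(k^*)\le v$ for some $k^*$ depending only on $\alpha,\delta,\beta$.

This suffices. By Markov's inequality, the component of $Y$ orthogonal to the top $k^*$ eigenvectors has length at most $\delta/4$, except with probability $\beta/2$. The unit ball in the span of those eigenvectors is covered by $(12/\delta)^{k^*}$ balls of radius $\delta/4$. Discard the exceptional types and those outside $T_R$, and divide the rest according to these balls.

*Parameters.* Set
$$\rho=\frac v{16}\Pr\big[g\ge30/\sqrt v\,\big],\qquad a=\frac{\rho^2}{2\kappa^2},$$
and take $\gamma$ and $D$ from Lemma 6. For an integer $k\ge0$, let $k^+$ be the least integer above $k$ such that, with $\lambda=1/k^+$, the right side of (4) is at most $2\rho$ and
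$$(3/\sqrt\rho)^k\sqrt{\kappa\lambda}\le\rho.\tag{5}$$
Starting from $0$, apply the map $k\mapsto k^+$ a total of $\lceil1/\rho\rceil$ times, and call the result $k^*$. Since $\tau(0)\le1$, one of these steps has $\tau(k)-\tau(k^+)\le\rho$. Fix this $k$, and suppose for contradiction that $\tau(k^+)>v$.

*Decomposition.* Let $\xi$ be the component of $Y$ orthogonal to the top $k^+$ eigenvectors. Fix a $\sqrt\rho$-net of the unit ball in the span of the top $k$ eigenvectors, with at most $(3/\sqrt\rho)^k$ points. Let $\theta(Y)$ be a net point nearest to the projection of $Y$ on that span. Then
$$Y=\theta(Y)+w+\xi,\qquad\mathbf E|w|^2\le2\rho,\qquad\mathbf E|\xi|^2>v,\qquad\mathbf E\,\xi\xi^\top\preceq\lambda I .$$
As an orthogonal projection of $Y$, the vector $\xi$ satisfies (3).

Let $\varphi:\mathbb R\to[0,1]$ be as in Lemma 7, equal to $0$ on $(-\infty,10]$ and to $1$ on $[20,\infty)$. Since $|\xi|^2\ge v/2$ with probability at least $v/2$, we have $\mathbf E\varphi(|\xi|g)\ge8\rho$. For the rest of the proof, let $t=\bar t+Lz$ be a fresh type independent of $Y$. Lemma 7 gives
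$$\mathbf E\varphi(\xi\cdot z)\ge6\rho.\tag{6}$$

*Contradiction.* For a net point $\theta$, let $Q_\theta$ be the event that $\|t-\bar t\|\le4$ and $|\theta\cdot z|\le2$. Since $\mathbf E\|t-\bar t\|^2\le4$ and $\mathbf E(\theta\cdot z)^2\le1$, it has probability at least $1/2$.

The vector $Y$ is the loading of an allocation in $X$, so $Y\cdot z\le\|t-\bar t\|$. If $Q_{\theta(Y)}$ occurs and $\xi\cdot z\ge10$, it follows that $w\cdot z\le-4$. Hence
$$\mathbf E\big[\varphi(\xi\cdot z)\mathbf 1_{Q_{\theta(Y)}}\big]\le\Pr[\,|w\cdot z|\ge4\,]\le\rho.\tag{7}$$

For a lower bound, let $f_\theta(z)=\mathbf E_Y[\mathbf 1\{\theta(Y)=\theta\}\,\varphi(\xi\cdot z)]$. Its derivative in a unit direction $y$ is at most $\mathbf E|\xi\cdot y|\le\sqrt\lambda$ in absolute value. By Lemma 2 its standard deviation is at most $\sqrt{\kappa\lambda}$, and so
$$\mathbf E[f_\theta\mathbf 1_{Q_\theta}]\ge\tfrac12\mathbf Ef_\theta-\sqrt{\kappa\lambda}.$$
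Sum over the net and apply (5) and (6). The left side of (7) is then at least $3\rho-\rho=2\rho$, a contradiction. ∎

## 4 Near-optimality of Finite-dimensional Projection

**Definition 2.** A *tariff with $K$ plans* consists of centers $x_1,\dots,x_K\in X$, a radius $\delta$, and non-negative fees. Plan $c$ is the set
$$X_c=\{x\in X:\sigma(x-x_c)\le\delta\}.$$
The agent either declines, or pays the fee of one plan and takes any allocation in it. Its value for plan $c$ is $V_c(t)=\max_{x\in X_c}t\cdot x$.

Since the agent chooses freely, a tariff is exactly incentive compatible and individually rational.

### 4.1 Two Necessary Conditions

A multiplicative guarantee requires some assumption on the distribution. With non-negative values, a plan is bought only if $\|t\|$ is at least its fee. So $K$ plans earn at most $K$ times the revenue of the best single price for all of $X$. For general distributions the optimal revenue can exceed the latter by an arbitrary factor, even with two goods (Hart and Nisan, 2019).

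Choice within a plan is also necessary. Let $m$ outcomes have independent standard exponential values. Every lottery satisfies $\mathbf Ee^{t\cdot x/2}\le2$ by convexity. So a menu of $K$ fixed lotteries earns at most $\mathbf E\max_c t\cdot x_c\le2\ln(2K)$. A uniform price of $\ln m$ earns at least $(1-1/e)\ln m$.

### 4.2 Log-concave Distributions

**Theorem 8.** *For every $\epsilon>0$ there is an integer $K(\epsilon)$ with the following property. For every dimension $m$, allocation space $X$, and log-concave distribution, there is a tariff with at most $K(\epsilon)$ plans such that:*

*(a) its revenue is at least $\mathrm{OPT}-\epsilon W$, however the agent breaks ties;*

*(b) there are constants $a_c$ with $\mathbf E\max_c|V_c(t)-t\cdot x_c-a_c|\le\epsilon W$.*

*In particular, for non-negative values, a number of plans depending only on $\epsilon$ earns $(1-\epsilon)\mathrm{OPT}$.*

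Part (b) is the sense in which the tariff is a projection. The agent's values for the $K$ centers determine its values for all the plans, up to a small error.

We prove the theorem in three steps. We build nested partitions of the types, select a good level (Lemma 10), and convert the cells of that level into plans (Lemma 11).

**The partitions.** Take the assignment of Lemma 4. Let $\beta=\alpha^2/(J+2)$ and $N_0=\alpha^{-2}+2$. For $l=0,\dots,J+1$, define
$$\delta_{l+1}=\frac{\alpha}{\sqrt{\kappa N_l}},\qquad N_{l+1}=N_l\cdot N(\alpha,\delta_{l+1},\beta).$$
These numbers depend only on $\alpha$. Apply Proposition 5 with each of the diameters $\delta_1,\dots,\delta_{J+2}$.

Call a type *exceptional* if $\|t\|>1/\alpha$ or if one of these applications leaves it uncovered. Exceptional types have probability at most $2\alpha^2$. Reassign them to the option $(0,0)$; from now on $(x(t),p(t))$ denotes the modified assignment. By Cauchy–Schwarz, expected utility and expected payment each fall by at most $2\alpha$. Thus
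$$U:=\mathbf E[t\cdot x(t)-p(t)]\ge\mathbf Eu-3\alpha,\qquad\mathbf Ep(t)\ge\mathrm{OPT}-5\sqrt\alpha.\tag{8}$$

The partition at level $l\in\{1,\dots,J+2\}$ has one cell for the exceptional types. It divides the other types according to $\lfloor p(t)/\alpha\rfloor$ and their clusters for $\delta_1,\dots,\delta_l$. Delete the types in null cells of the finest level. The partitions are nested, and level $l$ has at most $N_l$ cells. Within a level-$l$ cell, prices differ by at most $\alpha$ and loadings by at most $\delta_l$. Let $c_l(t)$ be the level-$l$ cell of $t$.

**Lemma 9.** *Let $1\le l\le J+1$.*

*(a) If $f_c$ has mean zero and is $\delta_{l+1}$-Lipschitz for each level-$l$ cell $c$, then $\mathbf E\max_c|f_c|\le\alpha$.*

*(b) There is a coupling of $t$ with a type $t'=\bar t+Lz'$ of law $\mu$ such that $t'$ is independent of $c_l(t)$ and $\delta_{l+1}\mathbf E|z-z'|\le\alpha$.*

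*Proof.* For (a), Lemma 2 gives $\mathbf E\max_c f_c^2\le\sum_c\operatorname{Var}f_c\le N_l\kappa\delta_{l+1}^2=\alpha^2$.

For (b), Lemma 2 and Cauchy–Schwarz give $|\mathbf E[f\mid c]-\mathbf Ef|\le\sqrt{\kappa/\mu(c)}$ for every $1$-Lipschitz $f$. By Kantorovich–Rubinstein duality, $\mu(\cdot\mid c)$ can be coupled with $\mu$ at expected distance at most $\sqrt{\kappa/\mu(c)}$. Use this coupling on each cell. Then $\mathbf E|z-z'|\le\sum_c\sqrt{\kappa\mu(c)}\le\sqrt{\kappa N_l}$. ∎

**Selecting a level.** For a level-$l$ cell $c$, let $x_c=\mathbf E[x(t)\mid c]\in X$. Define the following functions on all of $T$:
$$u_c(t)=\sup_{s\in c}\{t\cdot x(s)-p(s)\},\qquad h_c(t)=\sup_{s\in c}\{-t\cdot x(s)\}.$$
The first is the utility from choosing among the options assigned to the cell. The second serves as a potential function.

Every loading in the cell is within $\delta_l$ of $\hat x_c$. Therefore we can write
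$$u_c(t)=t\cdot x_c+b_c+f_c(t),\qquad h_c(t)=-t\cdot x_c+\omega_c+\tilde f_c(t),\tag{9}$$
where $b_c,\omega_c$ are constants and $f_c,\tilde f_c$ are $\delta_l$-Lipschitz with mean zero under $\mu$. Write $x^l=x_{c_l(t)}$, and set
$$A_l=\mathbf E[t\cdot x^l],\qquad B_l=\mathbf E\,b_{c_l(t)},\qquad H_l=\mathbf E\,\omega_{c_l(t)}.$$
We have $-\mathbf E[p\mid c]\le u_c(t)-t\cdot x_c\le2\|t\|$ and $0\le h_c(t)+t\cdot x_c\le2\|t\|$. Hence
$$|A_l|\le1,\qquad-1\le B_l\le2,\qquad0\le H_l\le2.\tag{10}$$

The quantity $A_l$ is the value of matching types to level-$l$ centers. The quantity $B_{l+1}$ is what an independently drawn type gains from choosing within a level-$(l+1)$ cell, net of prices. The next lemma says that, for some $l$, these two account for almost all of the agent's utility.

**Lemma 10.** *There is a level $l\in\{1,\dots,J\}$ with $A_l+B_{l+1}\ge\mathbf Eu-14\alpha$.*

*Proof.* Fix $l\le J$ and take $t'$ from Lemma 9(b). The vectors $x^l$ and $x^{l+1}$ remain functions of $t$.

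By definition, $u_{c_l(t)}(t')\ge t'\cdot x(t)-p(t)$. Since $t'$ is independent of $c_l(t)$, the left side has expectation $\mathbf E[t'\cdot x^l]+B_l$. Thus
$$U\le\mathbf E[t'\cdot x^l]+B_l+\mathbf E[(t-t')\cdot x(t)].$$
Replacing $x(t)$ by $x^{l+1}$ changes the last term by at most $\delta_{l+1}\mathbf E|z-z'|\le\alpha$. Therefore
$$U\le A_{l+1}+B_l+\mathbf E\big[t'\cdot(x^l-x^{l+1})\big]+\alpha.\tag{11}$$

To bound the remaining expectation, let $d\subset c$ be cells of levels $l+1$ and $l$. Let $e$ range over the level-$(l+2)$ cells in $d$. Since $h_c\ge h_e$ for each $e$,
$$h_c(t')\ge-t'\cdot x_d+\sum_e\mu(e\mid d)\,\omega_e+\sum_e\mu(e\mid d)\,\tilde f_e(t').$$
The last sum is a mean-zero, $\delta_{l+2}$-Lipschitz function indexed by $d$. By Lemma 9(a) at level $l+1$, its largest absolute value over $d$ has expectation at most $\alpha$. Put $c=c_l(t)$ and $d=c_{l+1}(t)$, and take expectations:
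$$-\mathbf E[t'\cdot x^l]+H_l\ge-\mathbf E[t'\cdot x^{l+1}]+H_{l+2}-\alpha .$$
Combining this with (11) gives
$$U\le A_{l+1}+B_l+H_l-H_{l+2}+2\alpha .$$

Sum over $l=1,\dots,J$. The $H$ terms telescope to at most $4$. By (10),
$$\sum_{l=1}^J(A_{l+1}+B_l)-\sum_{l=1}^J(A_l+B_{l+1})=(A_{J+1}-A_1)+(B_1-B_{J+1})\le5 .$$
So the average of $A_l+B_{l+1}$ is at least $U-9/J-2\alpha=U-11\alpha$. The lemma follows from (8). ∎

**The tariff.** Fix the level $l$ of Lemma 10, and let $\delta=\delta_{l+1}$. The next lemma allows some slack in the shape of the plans, which Section 5 will use.

**Lemma 11.** *For each level-$l$ cell $c$, let $X_c$ be any compact set with*
$$\{x\in X:\sigma(x-x_c)\le\delta\}\subset X_c\subset\{x\in X:\sigma(x-x_c)\le6\delta\}.$$
*There are fees in the grid*
$$\mathcal G=\{(1-\sqrt\alpha)\,j\alpha:\ j\in\mathbb Z,\ 0\le j\alpha\le2+1/\alpha\}$$
*for which the plans $X_c$ earn at least $\mathrm{OPT}-36\sqrt\alpha$, however ties are broken.*

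*Proof.* Let $d$ range over the level-$(l+1)$ cells in $c$. Define
$$\bar u_c=\sum_d\mu(d\mid c)\,u_d,\qquad\ell_c(t)=t\cdot x_c+\sum_d\mu(d\mid c)\,b_d,\qquad P_c=\mathbf E[V_c(t)-\bar u_c(t)],$$
where the expectation is over all types. The numbers $P_c$ are provisional fees.

First we compare them with the assigned prices. Choose any type $s_d\in d$ for each $d$. The allocation $\sum_d\mu(d\mid c)\,x(s_d)$ lies in $X$ and is within $\sigma$-distance $\delta$ of $x_c$, so it belongs to $X_c$. Taking the supremum over these choices gives $\bar u_c\le V_c-\inf_{s\in c}p(s)$. Also $V_c(t)\le\|t\|$ and $\bar u_c(t)\ge-\|t\|-1/\alpha$. Hence
$$0\le P_c\le2+1/\alpha,\qquad P_{c_l(t)}\ge p(t)-\alpha.\tag{12}$$

Next we bound the regret of plan $c_l(t)$. The functions $\bar u_c-\ell_c$ have mean zero and are $\delta$-Lipschitz, by (9). The functions $V_c-P_c-\ell_c$ have mean zero and are $6\delta$-Lipschitz. By Lemma 9(a),
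$$\mathbf E\max_c|\bar u_c-\ell_c|\le\alpha,\qquad\mathbf E\max_c|V_c-P_c-\ell_c|\le6\alpha.\tag{13}$$
All assigned options belong to $\mathcal M$, so $\bar u_c\le u$. Also $u\ge0$. By (13), the agent's best utility at the provisional fees has expectation at most $\mathbf Eu+7\alpha$. Its expected utility from plan $c_l(t)$ is at least
$$\mathbf E\,\ell_{c_l(t)}(t)-6\alpha=A_l+B_{l+1}-6\alpha\ge\mathbf Eu-20\alpha .$$
So plan $c_l(t)$ has expected regret at most $27\alpha$.

Round each $P_c$ down to a multiple of $\alpha$. The expected regret is now at most $28\alpha$. Then multiply all fees by $1-\sqrt\alpha$. By Lemma 3, (12) and (8), the revenue is at least
$$(1-\sqrt\alpha)\big(\mathbf Ep(t)-2\alpha-28\sqrt\alpha\big)\ge\mathrm{OPT}-36\sqrt\alpha.\qquad∎$$

*Proof of Theorem 8.* The case $W=0$ is trivial, so scale to $W=1$. Choose $\alpha$ with $36\sqrt\alpha\le\epsilon$, and let $K(\epsilon)=N_J$. Apply Lemma 11 to the plans with centers $x_c$ and radius $\delta$. This gives (a), and (13) gives (b). The last statement follows from (2). ∎

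### 4.3 Extension to Production Costs

Suppose the seller has a continuous convex cost $\chi(x)\ge0$ with $\chi(0)=0$. Replace the type by $(t,-1)$, which is still log-concave. Replace $X$ by
$$\{(x,y):x\in X,\ \chi(x)\le y\le\max_X\chi\}.$$
The optimal revenue of this instance equals the optimal profit of the original one, and its scale is at most $W+\max_X\chi$. Theorem 8 therefore gives a menu of $K(\epsilon)$ two-part tariffs, in which the agent pays the fee of a plan plus the cost of what it takes. The loss of profit is at most $\epsilon(W+\max_X\chi)$.

## 5 Computing Tariffs from Samples

The construction above starts from a near-optimal mechanism, which the seller does not know. This section shows that approximate centers can be found without it, by maximizing a penalized surplus at random Gaussian types.

We count arithmetic operations on real numbers, Gaussian draws, and *convex programs over $X$*. Such a program maximizes a concave quadratic function over $X$, subject to at most one convex quadratic constraint. We treat these programs as solved exactly. The ellipsoid method solves them to any accuracy in polynomial time whenever $X$ is a rational polytope over which linear functions can be maximized in polynomial time (Grötschel et al., 1988). This covers unit-demand and additive preferences, as well as matroid and matching constraints.

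**Theorem 12.** *For every $\epsilon>0$ there is an algorithm that takes $O_\epsilon(m^2)$ samples from an unknown log-concave distribution and uses $(2m)^{O_\epsilon(1)}$ operations and convex programs over $X$. With probability at least $0.9$, it outputs a tariff with $O_\epsilon(1)$ plans and revenue at least $\mathrm{OPT}-\epsilon W$. The plans are defined by an estimated covariance matrix. For non-negative values, the guarantee can be taken to be $(1-\epsilon)\mathrm{OPT}$.*

We need one further known inequality.

**Lemma 13** (Bizeul, 2026, Theorem 1.2, building on work of Bizeul and Klartag). *There is a universal constant $C'$ such that, for every seminorm $q$ on $\mathbb R^n$, every isotropic log-concave $z$, and a standard Gaussian vector $G$,*
$$\mathbf E\,q(G)\le C'\sqrt{\ln(en)}\;\mathbf E\,q(z).$$

Let $\Sigma=LL^\top$. By Lemma 1 and Chebyshev's inequality, $O(m^2)$ samples give estimates satisfying
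$$W\le\tilde W\le2W,\qquad\tfrac12\Sigma\preceq\tilde\Sigma\preceq2\Sigma$$
with probability at least $0.99$. For $\tilde W^2$, take twice the sample mean of $\|t\|^2$. For $\tilde\Sigma$, average $\frac12(t-t')(t-t')^\top$ over independent pairs; in the coordinates $z$, each entry of a summand has bounded variance.

Condition on such estimates and scale so that $\tilde W=1$. Let $\tilde\sigma(x)^2=x^\top\tilde\Sigma x$. For $g\sim\mathcal N(0,\tilde\Sigma)$, Jensen's inequality and Lemma 13 give
$$\mathbf E\|g\|\le\sqrt2\,\mathbf E\|LG\|\le3C'\sqrt{\ln(em)}=:\Lambda .$$

**Lemma 14.** *Let $\delta>0$ and $b=16\Lambda/\delta^2$. Let $y(g)$ maximize $g\cdot y-\frac b2\tilde\sigma(y)^2$ over $y\in X$. For every fixed $x\in X$,*
$$\Pr[\sigma(y(g)-x)\le\delta]\ge\tfrac12e^{-b^2}=(2m)^{-O(1/\delta^4)} .$$

*Proof.* Write $g=b\tilde\Sigma x+g'$. Up to a constant, the objective is $g'\cdot y-\frac b2\tilde\sigma(y-x)^2$. Comparing $y(g)$ with $x$ gives $\frac b2\tilde\sigma(y(g)-x)^2\le2\|g'\|$. If $\|g'\|\le2\Lambda$, then
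$$\sigma(y(g)-x)^2\le2\tilde\sigma(y(g)-x)^2\le\delta^2 .$$

The set $S=\{g':\|g'\|\le2\Lambda\}$ is symmetric and has probability at least $1/2$ under $\mathcal N(0,\tilde\Sigma)$. By the Gaussian change of measure and symmetry,
$$\Pr[g\in b\tilde\Sigma x+S]=e^{-b^2\tilde\sigma(x)^2/2}\,\mathbf E\big[\mathbf 1_S(g)\cosh(b\,g\cdot x)\big]\ge\tfrac12e^{-b^2},$$
since $\tilde\sigma(x)^2\le2$. ∎

*Proof of Theorem 12.* Choose $\alpha=1/J$ with $76\sqrt\alpha\le\epsilon$. After the estimation above, the algorithm proceeds as follows.

1. For each $\delta\in\{\delta_2,\dots,\delta_{J+1}\}$, draw a list of $\lceil2e^{b^2}\ln(100N_J)\rceil$ points $y(g)$ as in Lemma 14.
2. For each such $\delta$, form every tariff with at most $N_J$ plans of the form $\{x\in X:\tilde\sigma(x-y)\le3\delta\}$, with $y$ in the list and fees in $\mathcal G$.
3. Estimate the revenue of each tariff on fresh samples, breaking ties toward lower fees. Output the best.

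There are $(2m)^{O_\epsilon(1)}$ candidate tariffs.

Consider the level, the radius $\delta$, and the centers $x_c$ of Lemma 11. They do not depend on the draws in step 1. By Lemma 14, with probability at least $0.99$ the list for $\delta$ contains, for every $c$, a point $y_c$ with $\sigma(y_c-x_c)\le\delta$.

The seminorms $\sigma$ and $\tilde\sigma$ differ by a factor of at most $\sqrt2$. Since $2\sqrt2<3$ and $3\sqrt2+1<6$, the plans centered at the $y_c$ satisfy the inclusions of Lemma 11. So some candidate earns at least $\mathrm{OPT}-36\sqrt\alpha$.

All payments lie in $[0,2+1/\alpha]$. By Hoeffding's inequality, $O_\epsilon(\ln(2m))$ samples estimate every candidate's revenue within $\alpha$, with probability at least $0.99$. The output then loses at most $38\sqrt\alpha$ in the rescaled units. In the original units this is at most $76\sqrt\alpha\,W\le\epsilon W$. The multiplicative guarantee follows from (2). ∎

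## 6 Discussion

Under log-concavity, the number of dimensions on which a seller needs to discriminate is governed by the accuracy she wants and not by the size of her product line.

Three limitations remain. First, our bound on $K(\epsilon)$ comes from two nested pigeonhole arguments, and we do not know its true order. Second, with production costs the loss is measured against gross values, so the guarantee is weak when costs absorb nearly all of the surplus. Third, the results are for a single agent. With several agents, changing one agent's choices changes what is feasible for the others, and the argument of Section 4 does not control this effect.

## Appendix A: Proofs from Section 3

### A.1 Proof of Lemma 7

We use Lindeberg's replacement method, one band of eigenvalues of $\mathbf E\,\xi\xi^\top$ at a time. Each replacement is controlled by applying the Poincaré inequality twice, in the spirit of Chatterjee (2009). Bands with large eigenvalues are replaced first, so that the error for a band involves only that band and those with smaller eigenvalues.

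**Bands.** For $j\ge0$, let $\lambda_j=2^{-j}\lambda$. Let $E_j$ be the span of the eigenvectors with eigenvalues in $(\lambda_j/2,\lambda_j]$. Let $\xi_j$ be the projection of $\xi$ on $E_j$, and let $v_j=\mathbf E|\xi_j|^2$. Only finitely many bands are non-trivial, and
$$\xi=\sum_j\xi_j\ \text{ almost surely},\qquad\sum_jv_j\le1,\qquad\dim E_j\le2v_j/\lambda_j .$$

**Interpolation.** Let $\Phi(y,V)=\mathbf E\varphi(y+\sqrt Vg)$ for $V\ge0$. Then $\partial_V\Phi=\frac12\partial_y^2\Phi$, and the first three derivatives of $\Phi$ in $y$ are bounded by $1$ in absolute value. For $r\in[0,1]$, set
$$\zeta=r\xi_j+\sum_{i>j}\xi_i,\qquad\Psi_j(r)=\mathbf E\,\Phi\big(\zeta\cdot z,\ |\xi|^2-|\zeta|^2\big).$$
We have $\Psi_0(1)=\mathbf E\varphi(\xi\cdot z)$ and $\Psi_j(0)=\Psi_{j+1}(1)$. For large $j$, $\Psi_j(0)=\mathbf E\varphi(|\xi|g)$. So it suffices to bound $\sum_j\sup_r|\Psi_j'(r)|$.

Fix $j$ and $r$. Define the vector field
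$$F(z)=\mathbf E_\xi\big[\xi_j\,\partial_y\Phi(\zeta\cdot z,|\xi|^2-|\zeta|^2)\big],$$
which takes values in $E_j$. Since $\xi_j\cdot\zeta=r|\xi_j|^2$,
$$\Psi_j'(r)=\mathbf E\big[(\xi_j\cdot z)\,\partial_y\Phi-r|\xi_j|^2\partial_y^2\Phi\big]=\mathbf E\big[z\cdot F(z)-\nabla\cdot F(z)\big].$$

**Two applications of the Poincaré inequality.** Use orthonormal coordinates that include a basis of $E_j$, and let $F_k$ be a component of $F$ in that basis. Since $z$ is isotropic,
$$\mathbf E[z_kF_k-\partial_kF_k]=\mathbf E\big[z_k\,(F_k-z\cdot\mathbf E\nabla F_k)\big].$$
The square of this quantity is at most
$$\operatorname{Var}(F_k-z\cdot\mathbf E\nabla F_k)\le\kappa\,\mathbf E|\nabla F_k-\mathbf E\nabla F_k|^2\le\kappa^2\,\mathbf E|\nabla^2F_k|^2,$$
by Lemma 2. Here $|\cdot|^2$ of a matrix or tensor is the sum of the squares of its entries. Summing over $k$ with Cauchy–Schwarz gives
$$\Psi_j'(r)^2\le\kappa^2\,\frac{2v_j}{\lambda_j}\;\mathbf E|\nabla^2F|^2.\tag{14}$$

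**The second derivative.** We have $\nabla^2F(z)=\mathbf E_\xi[\xi_j\otimes\zeta\otimes\zeta\;\partial_y^3\Phi]$. Let $\xi'$ be an independent copy of $\xi$, with corresponding vector $\zeta'$. For every $z$,
$$|\nabla^2F(z)|^2\le\mathbf E\big[\,|\xi_j\cdot\xi_j'|\,(\zeta\cdot\zeta')^2\big]\le a\,\mathbf E(\zeta\cdot\zeta')^2+\Pr[\,|\xi\cdot\xi_j'|\ge a\,].$$

For the first term, the matrix $\mathbf E\,\zeta\zeta^\top$ is diagonal in the eigenbasis, so
$$\mathbf E(\zeta\cdot\zeta')^2=|\mathbf E\,\zeta\zeta^\top|^2\le\sum_{i\ge j}\lambda_iv_i .$$
For the second term, condition on $\xi'$ and apply (3) with $\theta=\xi_j'\in E_j$. Since $\mathbf E_\xi(\xi\cdot\theta)^2\le\lambda_j$, the probability is at most $D\lambda_j^{1+\gamma}$.

Substituting both bounds in (14) gives
$$|\Psi_j'(r)|\le\kappa\sqrt{v_j}\,\Big(2a\sum_{i\ge j}2^{j-i}v_i+2D\lambda_j^\gamma\Big)^{1/2}.$$
Finally, sum over $j$ with Cauchy–Schwarz. Since
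$$\sum_jv_j\le1,\qquad\sum_j\sum_{i\ge j}2^{j-i}v_i\le2,\qquad\sum_j\lambda_j^\gamma=\frac{\lambda^\gamma}{1-2^{-\gamma}},$$
this gives (4). ∎
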